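\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{assumption}[definition]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Av}{\mathbb{A}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\sx}{\mathsf{x}}
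\newcommand{\sfp}{\mathsf{p}}
\newcommand{\wM}{\widehat M}

\title{Optimal Control of Stochastic Parabolic Systems\\ with Controlled Space-Time White Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study optimal control of parabolic stochastic evolution equations in which a nondegenerate cylindrical noise is multiplied by an operator depending on both the state and the control. The model case is the stochastic heat equation with multiplicative space-time white noise whose intensity is controlled at every point. For every continuous terminal reward of linear growth, we prove that the value functional is the unique classical solution of the fully nonlinear Hamilton-Jacobi-Bellman (HJB) equation, with a Hessian that is continuous in trace norm. The ellipticity ratio is arbitrary, and the covariances of two controls need not differ by a compact operator. We deduce a necessary and sufficient condition for optimality and construct optimal feedback controls. We also show that dimension-free H\"older estimates are false in this setting: at a fixed ellipticity ratio the Evans-Krylov exponent is exponentially small in the dimension, and the Hessian of the value functional can fail to be H\"older continuous of any order.
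\end{abstract}

\section{Introduction}

Let $H$ and $\Xi$ be real separable Hilbert spaces, and let $W$ be a cylindrical Wiener process in $\Xi$ on a filtered probability space satisfying the usual conditions. Write $\mathcal U[t,T]$ for the set of progressively measurable processes $\bu=\{u_s,\ s\in[t,T]\}$ with values in a Polish space $U$. Let $A$ be a negative self-adjoint operator in $H$ with compact inverse, and let $G=(-A)^{-\gamma}$ for some $\gamma\ge0$. We consider the controlled stochastic evolution equation
\begin{equation}\label{state}
dX_s=AX_s\,ds+G\,b(X_s,u_s)\,ds+G\,\sigma(X_s,u_s)\,dW_s,\quad s\in(t,T];\qquad X_t=x\in H,
\end{equation}
where $\sigma\sigma^*$ lies between two positive multiples of the identity. The noise is white if $\gamma=0$, and of trace class if $G$ is Hilbert-Schmidt. The main example is
\begin{equation}\label{she}
\partial_sy=\partial_\xi^2y+b_0\big(y,u(s,\xi)\big)+\sigma_0\big(y,u(s,\xi)\big)\dot W(s,\xi),\qquad \xi\in(0,1),
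\end{equation}
with space-time white noise $\dot W$. The reward and the value functional are
\begin{equation}\label{value}
J(t,x,\bu):=\E\Big[\int_t^Tq(X_s,u_s)\,ds+\phi(X_T)\Big],\qquad V(t,x):=\sup_{\bu\in\mathcal U[t,T]}J(t,x,\bu).
\end{equation}
With the notation $\nabla_G^2v=G\,\nabla^2v\,G$, dynamic programming leads to the Hamilton-Jacobi-Bellman (HJB) equation
\begin{equation}\label{hjb}
v_t+\la Ax,\nabla v\ra+\bH(x,\nabla v,\nabla_G^2v)=0,\quad t<T;\qquad v(T,\cdot)=\phi,
\end{equation}
where $\bH(x,p,M):=\sup_{u\in U}\cH(x,p,M,u)$ and
\[
\cH(x,p,M,u):=\la b(x,u),Gp\ra+\tfrac12\Tr\big(\sigma\sigma^*(x,u)M\big)+q(x,u).
\]
The purpose of this equation is to find optimal controls by maximizing $\cH$. When $\sigma$ depends on the control, the maximizer depends on the Hessian of $V$. One therefore needs to know that this Hessian exists, has a trace, and varies continuously.

Fully nonlinear HJB equations in Hilbert spaces have been studied mainly through viscosity solutions, starting with Lions \cite{Lions} and \'Swi\c{e}ch \cite{Sw}; see Fabbri, Gozzi and \'Swi\c{e}ch \cite{FGS}. Tang and Zhou \cite{TZ} recently removed the $B$-continuity assumption from this theory, for Hilbert-Schmidt diffusion coefficients. These results identify $V$, but give no derivatives. Differentiable solutions are available for semilinear equations, where the control does not enter the noise \cite{CDP,Go,FT}. For fully nonlinear equations, Lions \cite{Lions} and \'Swi\c{e}ch and Teixeira \cite{ST} bounded second derivatives in nondegenerate directions in the absence of an unbounded operator. De Feo, \'Swi\c{e}ch and Wessels \cite{DSW} proved $C^{1,1}$ regularity with an unbounded operator under convexity-type conditions, and obtained optimal feedbacks when the noise is not controlled. For \eqref{she}, even the linear equation without control is delicate: the derivative estimates that give a meaning to its terms are due to Br\'ehier and Debussche \cite{BD}, who use Malliavin calculus. We know of no earlier result on the classical solvability of the HJB equation of \eqref{she} with controlled $\sigma_0$.

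We prove that $V$ is the unique classical solution of \eqref{hjb}, and we derive the optimal synthesis (Theorem \ref{main}). In contrast with \cite{TZ}, we assume a parabolic equation with nondegenerate noise, time-independent coefficients with bounded second differences, and a non-recursive reward. On the other hand, the diffusion need not be Hilbert-Schmidt, and $\phi$ is only continuous.

In finite dimensions, classical solvability is the theorem of Evans \cite{Ev} and Krylov \cite{Kr82}. It is proved through a H\"older estimate for the Hessian, which rests on the weak Harnack inequality; see also \cite{CS}. Harnack's inequality fails in infinite dimensions already for linear equations \cite{BG}. We show that the H\"older estimate fails as well (Theorem \ref{sharp}). For covariances between $I$ and $4I$ in $\R^n$ its exponent is at most $e^{-cn}$, and under our assumptions $\nabla^2V$ need not be H\"older continuous of any order. Thus our theorem cannot be obtained from H\"older estimates that are uniform in the dimension.

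We instead study the set of all limits, at a fixed point, of the Hessians of finite-dimensional approximations. We use the classical fact, also basic to \cite{Ev,Kr82}, that the Hessian is almost a supermartingale along optimal trajectories. It follows that a trajectory started near an extremal point of the limit set sees an almost constant Hessian. Two further arguments are needed.

First, some of the trace might escape to high frequencies. On a time interval of length $r$, we use the supermartingale property for the eigenvalues of $-A$ below $r^{-9/10}$, and an energy estimate for the adjoint equation above that level. This excludes a loss of trace at extremal points.

Second, two extremal points have to be compared, although the laws of their trajectories may be mutually singular. We run the two trajectories independently and apply the monotonicity of the gradient of a convex function to their endpoints. Minty's device \cite{Mi} then shows that the two Hessians agree. Once there is only one extremal point, ellipticity reduces the limit set to that point.

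Section 2 fixes notation. Section 3 contains the assumptions and the main theorem. Section 4 gives a priori estimates, and Section 5 proves existence. Uniqueness, optimal feedbacks and examples are in Section 6. Section 7 shows that H\"older estimates fail.

\section{Preliminaries}

\subsection{Notation}

Put $S:=-A$. Let $\{e_k\}$ be an orthonormal basis with $Se_k=\lambda_ke_k$ and $0<\lambda_1\le\lambda_2\le\cdots\to\infty$. For $\rho\in\R$, the space $H^\rho$ has norm $|x|_\rho:=|S^\rho x|$. The projection onto $H_n:=\operatorname{span}(e_1,\dots,e_n)$ is $P_n$. The projection onto $\operatorname{span}\{e_k:\lambda_k\le\lambda\}$ is $\Pi_\lambda$, and $Q_\lambda:=I-\Pi_\lambda$.

The operator, trace and Hilbert-Schmidt norms are $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$. The space of self-adjoint trace class operators is $\cS_1$. Norms of random variables are written $\|\cdot\|_{L^k}$.

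We fix the exponents
\begin{equation}\label{exps}
\theta=0.26,\qquad \kappa=0.2,\qquad \alpha=0.82,\qquad \beta:=1-\alpha-\frac{\theta}{2\alpha}>0 .
\end{equation}
They are not optimized. What matters for \eqref{she} is that $\theta>1/4$. We set
\[
\Gamma:=G^2S^{-2\theta},\qquad \cD:=[0,T)\times H^\kappa,\qquad m(t,x):=1+(T-t)^{-1}+|x|_\kappa .
\]
For $x\in H^\kappa$ and $p\in H^{1-\kappa}$, the expression $\la Ax,p\ra$ means $-\la S^\kappa x,S^{1-\kappa}p\ra$. The embedding $H^\alpha\subset H^{1-\kappa}$ is compact.

\subsection{Traces and extremal points}

If $0\le M\in\cS_1$, then
\begin{equation}\label{trace}
\|M-P_kMP_k\|_1\le2\,(\Tr M)^{1/2}\big(\Tr (I-P_k)M\big)^{1/2}.
\end{equation}
To see this, write $M-P_kMP_k=(I-P_k)M+P_kM(I-P_k)$, factor $M=M^{1/2}M^{1/2}$, and use $\|KK'\|_1\le\|K\|_2\|K'\|_2$.

Let $\cK$ be a nonempty compact metric space, and let $\mathcal L$ be a countable family of continuous real functions that separates its points. We call $k^*\in\cK$ \emph{extremal} if the Dirac mass at $k^*$ is the only probability measure $\mu$ on $\cK$ such that $\int\ell\,d\mu\le\ell(k^*)$ for all $\ell\in\mathcal L$.

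\begin{lemma}\label{lex}
Every $\ell\in\mathcal L$ attains its minimum at an extremal point.
\end{lemma}

\begin{proof}
Enumerate $\mathcal L$ with $\ell_1=\ell$. Let $\cK_0=\cK$, and let $\cK_j$ be the set of minimizers of $\ell_j$ on $\cK_{j-1}$. These compact sets intersect in exactly one point $k^*$. If $\int\ell_j\,d\mu\le\ell_j(k^*)$ for all $j$, then by induction $\mu(\cK_j)=1$ for all $j$.
\end{proof}

\section{Stochastic optimal control problems}

The following assumption is in force throughout Sections 3--6.

\begin{assumption}\label{ass}
There are constants $L,\nu>0$ such that the following hold.
\begin{description}
\item[(i)] $\Tr\Gamma=\sum_k\lambda_k^{-2\gamma-2\theta}<\infty$.
\item[(ii)] The maps $b:H\times U\to H$, $q:H\times U\to\R$ and $\phi:H\to\R$ are continuous. The map $\sigma:H\times U\to L(\Xi,H)$ and its adjoint are strongly continuous. Moreover,
\[
|b(x,u)|+|q(x,u)|+|\phi(x)|\le L(1+|x|),\qquad 2\nu I\le\sigma\sigma^*(x,u)\le LI.
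\]
\item[(iii)] For each $u\in U$, the map $\mathbf c:=(b,S^{-\theta}\sigma,q)(\cdot,u)$ satisfies
\[
|\mathbf c(x+h)-\mathbf c(x)|\le L|h|,\qquad |\mathbf c(x+h)+\mathbf c(x-h)-2\mathbf c(x)|\le L|h|_{1/8}^2,
\]
where differences of the second component are measured in Hilbert-Schmidt norm.
\end{description}
\end{assumption}

Constants $C$ and exponents $c$ may change from line to line. In Sections 3--6 they never depend on the control or on the dimension of an approximation.

Since $\|e^{lA}S^\theta\|\le Cl^{-\theta}$ and $\theta<1/2$, equation \eqref{state} has a unique continuous mild solution, with moments of all orders \cite[Chapter 7]{DPZ}.

\begin{lemma}\label{statelem}
Let $X$ be a mild solution of $dX_s=AX_sds+G(b_sds+\sigma_sdW_s)$, $X_t=x$, where $|b_s|\le C(1+|X_s|)$ and $\|\sigma_s\|\le C$. Put $Y_s:=X_s-e^{(s-t)A}x$. For $k\ge2$, $0\le\rho\le\frac12-\theta$ and $s,s'\in[t,T]$,
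\begin{equation}\label{incr}
\big\||Y_s-Y_{s'}|_\rho\big\|_{L^k}\le C_k(1+|x|)\,|s-s'|^{1/2-\theta-\rho}.
\end{equation}
For bounded $x$, the laws of all such processes $Y$ are tight in $C([t,T];H^\kappa)$.
\end{lemma}

\begin{proof}
For $\delta>0$,
\begin{align*}
\int_0^\delta\|S^\rho e^{lA}G\|_2^2\,dl+\int_0^\infty\|S^\rho(e^{\delta A}-I)e^{lA}G\|_2^2\,dl
&\le C\sum_j\lambda_j^{2\rho-2\gamma-1}\min(1,\delta\lambda_j)\\
&\le C\delta^{1-2\theta-2\rho}\Tr\Gamma .
\end{align*}
The Burkholder-Davis-Gundy inequality gives \eqref{incr} for the stochastic convolution. Gronwall's lemma then gives $\|X_s\|_{L^k}\le C_k(1+|x|)$, so the drift contributes at most $C_k(1+|x|)|s-s'|^{1/2}$. Tightness follows from Kolmogorov's criterion with $\kappa<\rho<\frac12-\theta$.
\end{proof}

In particular the state belongs to $H^\kappa$ at all times $s>t$.

\begin{lemma}\label{ham}
The function $\cH$ is continuous in $u$. It is continuous in $(x,p,M)\in H\times H\times\cS_1$, uniformly in $u$. If $M\ge M'$, then $\bH(x,p,M)\ge\bH(x,p,M')+\nu\Tr(M-M')$.
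\end{lemma}

\begin{proof}
Since $\cH$ is uniformly Lipschitz in $M\in\cS_1$, it suffices to prove continuity in the other variables when $M=P_kMP_k$. Then only $P_k\sigma$ enters. In Hilbert-Schmidt norm, $P_k\sigma$ is continuous in $u$ and uniformly Lipschitz in $x$. The last assertion follows from $\sigma\sigma^*\ge2\nu I$.
\end{proof}

Write $\partial_k$ for the derivative along $e_k$. Let $\nabla v:=\sum_k\partial_kv\,e_k$, and let $\nabla_G^2v$ be the operator with matrix entries $(\lambda_j\lambda_k)^{-\gamma}\partial_j\partial_kv$.

\begin{definition}\label{classical}
A functional $v\in C([0,T]\times H)$ with $|v(t,x)|\le C(1+|x|)$ is a classical solution of \eqref{hjb} if
\begin{description}
\item[(i)] $v_t$, $\partial_kv$ and $\partial_j\partial_kv$ exist on $\cD$;
\item[(ii)] $\bD v:=(v_t,\nabla v,\nabla_G^2v)$ is continuous from $\cD$ to $\R\times H^{1-\kappa}\times\cS_1$, with norm at most $Cm^c$ for some $C$ and $c$;
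\item[(iii)] the equation holds at every point of $\cD$, and $v(T,\cdot)=\phi$.
\end{description}
\end{definition}

For $\gamma=0$, such a functional is of class $C^{1,2}$ on $[0,T)\times H^\kappa$ in the sense of Fr\'echet, as one sees by integrating along segments. Unlike the definition in \cite{TZ}, ours shares the operator $A$ between $x$ and $\nabla v$.

\begin{theorem}\label{main}
Let Assumption \ref{ass} hold.
\begin{description}
\item[(i)] The value functional $V$ is the unique classical solution of \eqref{hjb}.
\item[(ii)] Let $\mathfrak g(s,y,u):=\bH(y,\nabla V,\nabla_G^2V)-\cH(y,\nabla V,\nabla_G^2V,u)\ge0$, with the derivatives evaluated at $(s,y)$. For all $(t,x)\in[0,T)\times H$ and $\bu\in\mathcal U[t,T]$,
\begin{equation}\label{gap}
V(t,x)-J(t,x,\bu)=\E\int_t^T\mathfrak g(s,X_s,u_s)\,ds .
\end{equation}
Thus $\bu$ is optimal if and only if $\mathfrak g(s,X_s,u_s)=0$ almost everywhere.
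\item[(iii)] Let $\mathbf a:\cD\to U$ be continuous, with $\mathfrak g(s,y,\mathbf a(s,y))=0$ on $\cD$. For every $(t,x)\in\cD$, equation \eqref{state} with $u_s=\mathbf a(s,X_s)$ has a solution on some filtered probability space, and this control is optimal.
\end{description}
\end{theorem}

The proof occupies the next three sections.

\section{Classical solutions to HJB equations: a priori estimates}

\subsection{Finite-dimensional equations}

Restrict $P_nb$, $P_n\sigma$, $q$ and $\phi$ to $x\in H_n$, mollify them in $x$ at scale $\varepsilon$, and compose the results with
\[
\chi(x):=\psi(\varepsilon\log|x|)\,x .
\]
Here $\psi$ is smooth with values in $[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We have $D\chi=\psi(\varepsilon\log|x|)I+O(\varepsilon)$ and $D^2\chi=O(\varepsilon)$.

Taking $\varepsilon$ small in terms of $n$, we obtain coefficients $b^n,\sigma^n,q^n,\phi^n$ that are smooth in $x$ and independent of $x$ outside a ball. They satisfy the upper bounds of Assumption \ref{ass}(ii) and (iii) on $H_n$ with a constant independent of $n$, and $\sigma^n(\sigma^n)^*\ge\nu P_n$. Moreover, for all $u$,
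\begin{equation}\label{close}
|b^n-P_nb|+\|\sigma^n-P_n\sigma\|_2+|q^n-q|+|\phi^n-\phi|\le1/n\qquad\text{if }x\in H_n,\ |x|\le n .
\end{equation}

Let $\cH^n$ be defined from these coefficients, and let $\{u_j\}$ be dense in $U$. Put
\[
\bH^n:=\frac1n\log\sum_{j\le n}e^{n\cH^n(\cdot,u_j)}=\max_\pi\sum_{j\le n}\pi_j\Big(\cH^n(\cdot,u_j)-\frac1n\log\pi_j\Big),
\]
where $\pi$ ranges over probability vectors. The maximizing $\pi_j$ is proportional to $e^{n\cH^n(\cdot,u_j)}$, and
\begin{equation}\label{soft}
0\le\bH^n-\max_{j\le n}\cH^n(\cdot,u_j)\le\frac{\log n}n .
\end{equation}
Let $v^n$ solve
\begin{equation}\label{hjbn}
v^n_t+\la Ax,\nabla v^n\ra+\bH^n(x,\nabla v^n,\nabla_G^2v^n)=0\ \text{ on }[0,T)\times H_n,\qquad v^n(T,\cdot)=\phi^n .
\end{equation}

In the variable $e^{(T-t)A}x$, this is a uniformly parabolic Bellman equation with a compact control set, whose data are bounded together with all their space and time derivatives. By Krylov's theorem, such an equation has a unique solution in $C^{1,2}_b$; see \cite{Kr87} and \cite[Theorem IV.4.2]{FS}. Since $\bH^n$ is smooth, the interior Evans-Krylov and Schauder estimates bound all derivatives of that solution on $[0,T']\times H_n$ for $T'<T$. These bounds depend on $n$. We use them only to justify stochastic calculus and to know that certain suprema are finite.

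\subsection{Optimal trajectories}

For the rest of this section, fix $n$ and $(t,x)\in[0,T)\times H_n$, and write $v=v^n$. Let $\pi(s,y)$ be the maximizer in \eqref{hjbn} at $(s,y)$. The \emph{optimal trajectory} from $(t,x)$ is the solution of
\[
dX_s=AX_s\,ds+G\bar b_s(X_s)\,ds+G\bar\sigma_s(X_s)\,dW_s,\qquad X_t=x .
\]
Here $W$ is cylindrical in $\Xi^n$ and, with $\pi=\pi(s,X_s)$,
\[
\bar b_s:=\sum_j\pi_jb^n(\cdot,u_j),\quad \bar\sigma_s:=\big(\sqrt{\pi_j}\,\sigma^n(\cdot,u_j)\big)_{j\le n},\quad \bar q_s:=\sum_j\pi_j\Big(q^n(\cdot,u_j)-\frac1n\log\pi_j\Big).
\]
These random coefficients obey the same bounds as $b^n,\sigma^n,q^n$. We omit the argument $X_s$ from now on. The symbol $D$ denotes differentiation in the state with $\pi$ frozen. For $h\in H_n$, let
\[
d\eta_s=(A\eta_s+G\,D\bar b_s\eta_s)\,ds+G(D\bar\sigma_s\eta_s)\,dW_s,\qquad\eta_t=h .
\]
Finally, put
\begin{gather*}
w_s:=v_t(s,X_s),\quad p_s:=\nabla v(s,X_s),\quad Z_s:=\nabla^2v(s,X_s)G,\quad M_s:=GZ_s,\\
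\varrho_s:=1+|p_s|+\|S^\theta M_s\|_2 .
\end{gather*}

\begin{lemma}\label{along}
For $t\le s<T$ we have $w_t=\E w_s$ and
\begin{gather}
dp_s=(Sp_s-R_s)\,ds+Z_s\bar\sigma_s\,dW_s,\qquad |R_s|\le C\varrho_s,\label{adj}\\
|\la p_t,h\ra-\E\la p_s,\eta_s\ra|\le C\,\E\int_t^s|\eta_l|\,dl,\label{first}\\
\la\nabla^2v(t,x)h,h\ra\ge\E\la M_sG^{-1}\eta_s,G^{-1}\eta_s\ra-C\,\E\int_t^s\varrho_l|\eta_l|_{1/8}^2\,dl.\label{second}
\end{gather}
\end{lemma}

\begin{proof}
Fix $s\in(t,T)$ and freeze $\pi=\pi(s,X_s)$. The function
\[
\Theta(l,y):=v_t+\la Ay+G\bar b_s(y),\nabla v\ra+\tfrac12\Tr\big(\bar\sigma_s\bar\sigma_s^*(y)\nabla_G^2v\big)+\bar q_s(y),
\]
with $v$ evaluated at $(l,y)$, is nonpositive and vanishes at $(s,X_s)$. At that point $\partial_l\Theta=0$, $\nabla\Theta=0$ and $\nabla^2\Theta\le0$.

By It\^o's formula, the first identity says that $w$ has no drift. The second gives \eqref{adj}, with
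\[
\la R_s,h\ra=\la Gp_s,D\bar b_sh\ra+\Tr\big(\bar\sigma_s^*M_s(D\bar\sigma_sh)\big)+D\bar q_sh .
\]
The trace is bounded by $C\|S^\theta M_s\|_2\|S^{-\theta}D\bar\sigma_sh\|_2\le C\varrho_s|h|$. The product rule now shows that $\la p,\eta\ra$ has drift $-D\bar q\,\eta$, which gives \eqref{first}.

Again by It\^o's formula, the drift of $\la\nabla^2v(s,X_s)\eta_s,\eta_s\ra$ equals
\[
\la\nabla^2\Theta\,\eta,\eta\ra-\la Gp,D^2\bar b(\eta,\eta)\ra-\Tr\big(\bar\sigma^*M\,D^2\bar\sigma(\eta,\eta)\big)-D^2\bar q(\eta,\eta).
\]
This is at most $C\varrho|\eta|_{1/8}^2$, and \eqref{second} follows.
\end{proof}

\begin{lemma}\label{tangent}
Write $\eta_{t+l}=e^{lA}h+G\tilde\eta_{t+l}$. For $\vartheta\in\{0,\theta\}$ and $0<l<T-t$,
\[
\big\||\eta_{t+l}|_{1/8}\big\|_{L^4}\le Cl^{-1/8-\vartheta}|h|_{-\vartheta},\qquad \|\tilde\eta_{t+l}\|_{L^4}\le Cl^{1/2-\theta-\vartheta}|h|_{-\vartheta}.
\]
In particular $\|G^{-1}\eta_{t+l}\|_{L^4}\le Cl^{-\gamma-\theta}|h|_{-\theta}$.
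\end{lemma}

\begin{proof}
For $\rho\in\{0,1/8\}$, the mild formulation and the Burkholder-Davis-Gundy and Minkowski inequalities give
\[
\big\||\tilde\eta_{t+l}|_\rho\big\|_{L^4}^2\le C\int_0^l(l-s)^{-2\theta-2\rho}\|\eta_{t+s}\|_{L^4}^2\,ds .
\]
Note that $2\theta+\frac14<1$ and $|e^{lA}h|_\rho\le Cl^{-\rho-\vartheta}|h|_{-\vartheta}$. The case $\rho=0$ and the singular Gronwall lemma \cite[Lemma 7.1.1]{He} yield $\|\eta_{t+l}\|_{L^4}\le Cl^{-\vartheta}|h|_{-\vartheta}$. Substituting this in the display proves the claims.
\end{proof}

\subsection{The estimates}

Apply It\^o's formula to $|Q_\lambda p_s|_\theta^2$, using \eqref{adj} and
\[
2|\la S^{2\theta}Q_\lambda p,R\ra|\le|Q_\lambda p|^2_{\theta+1/2}+\lambda^{2\theta-1}|R|^2 .
\]
We obtain the energy inequality
\begin{equation}\label{energy}
\E\int_t^s\Big(|Q_\lambda p_l|^2_{\theta+1/2}+\nu\|S^\theta Q_\lambda Z_l\|_2^2\Big)dl\le\E|Q_\lambda p_s|_\theta^2+C\lambda^{2\theta-1}\E\int_t^s\varrho_l^2\,dl .
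\end{equation}
It controls traces, because $GS^{-\theta}$ is Hilbert-Schmidt:
\begin{equation}\label{trZ}
\|Q_\lambda M_l\|_1\le C\|S^\theta Q_\lambda Z_l\|_2,\qquad\|M_l\|_1\le C\|S^\theta Z_l\|_2 .
\end{equation}

Put $\delta_0:=\min\{1,(T-t)/2\}$ and $m_0:=1+(T-t)^{-1}+|x|$. The gradient bound in the next lemma follows the idea of the Bismut-Elworthy-Li formula \cite{EL}.

\begin{lemma}\label{basic}
We have $|v(t,x)|\le C(1+|x|)$ and
\[
|\nabla v(t,x)|_\theta+|v_t(t,x)|+\E\int_t^{t+\delta_0}\|S^\theta Z_s\|_2^2\,ds\le Cm_0^c .
\]
\end{lemma}

\begin{proof}
It\^o's formula gives
\begin{equation}\label{rep}
v(t,x)+\int_t^T\la Gp_s,\bar\sigma_s\,dW_s\ra=\phi^n(X_T)+\int_t^T\bar q_s\,ds .
\end{equation}
Hence $|v(t,x)|^2+\nu\E\int_t^T|Gp_s|^2ds\le C(1+|x|)^2$. In \eqref{first}, write $\la p_s,\eta_s\ra=\la Gp_s,G^{-1}\eta_s\ra$ and average over $s\in[t+\delta_0/2,t+\delta_0]$. Lemma \ref{tangent} gives $|\la p_t,h\ra|\le Cm_0^c|h|_{-\theta}$. This is the bound on $\nabla v$. It holds at every point, so Lemma \ref{statelem} gives $\E|p_s|_\theta^2\le Cm_0^c$ for $s\le t+\delta_0$.

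In the rest of the proof, integrals are over $[t,t+\delta_0]$. It\^o's formula for $|\Pi_\lambda p|_\theta^2$ and Young's inequality give
\[
\E\int\Big(|\Pi_\lambda p|^2_{\theta+1/2}+\nu\|S^\theta\Pi_\lambda Z\|_2^2\Big)\le C_\lambda m_0^c+\lambda^{2\theta-1}\E\int\varrho^2 .
\]
Add \eqref{energy}, and use $\varrho\le1+|p|+C\|S^\theta Z\|_2$. For a large fixed $\lambda$, the terms containing $Z$ on the right are absorbed. Thus
\[
\E\int\Big(|p|^2_{\theta+1/2}+\|S^\theta Z\|_2^2\Big)\le Cm_0^c .
\]
Finally, \eqref{hjbn} and \eqref{trZ} give
\[
|w|\le|X|_{1/2-\theta}|p|_{1/2+\theta}+C(1+|X|)(1+|p|)+C\|S^\theta Z\|_2 .
\]
We have $\E\int|X|^2_{1/2-\theta}\le C(1+|x|)^2$ by Lemma \ref{statelem}. Since $w_t=\delta_0^{-1}\E\int w$, the bound on $v_t$ follows.
\end{proof}

As in \cite{Kr80,Lions}, we obtain an upper bound for the Hessian from a lower bound and the equation. Here, however, both the lower bound and the term $\la Ax,\nabla v\ra$ depend on the Hessian itself. The estimates have to be closed simultaneously.

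\begin{theorem}\label{apriori}
There are $C$ and $c$, independent of $n$, such that on $[0,T)\times H_n$
\begin{equation}\label{bounds}
|v_t|+|\nabla v|_\alpha+\|\nabla_G^2v\|_1\le Cm^c,\qquad\nabla^2v\ge-Cm^cS^{-2\theta}.
\end{equation}
Moreover, for $0<r\le\delta_0$,
\begin{equation}\label{rho}
r^{\theta/\alpha-1}\,\E\int_t^{t+r}\varrho_s^2\,ds+\int_0^rl^{-\alpha}\|\varrho_{t+l}\|_{L^2}\,dl\le Cm(t,x)^c .
\end{equation}
\end{theorem}

\begin{proof}
Let $\Psi:=1+|\nabla v|_\alpha+\|\nabla_G^2v\|_1$ and $\Psi^*:=\sup_{t\le s\le t+\delta_0}\|\Psi(s,X_s)\|_{L^2}$.

\emph{Step 1. Bounds on $\varrho$.} Put $I(r):=\E\int_t^{t+r}\varrho_s^2ds$. For $\lambda\ge1$ we have $\varrho\le C\lambda^\theta\Psi+C\|S^\theta Q_\lambda Z\|_2$. Hence, by \eqref{energy},
\[
I(r)\le C\big(r\lambda^{2\theta}+\lambda^{2\theta-2\alpha}\big)(\Psi^*)^2+C\lambda^{2\theta-1}I(r).
\]
Take $\lambda$ to be a large constant times $r^{-1/(2\alpha)}$. This gives the first inequality in
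\begin{equation}\label{Ir}
I(r)\le Cr^{1-\theta/\alpha}(\Psi^*)^2,\qquad\int_0^rl^{-\alpha}\|\varrho_{t+l}\|_{L^2}\,dl\le Cr^\beta\Psi^* .
\end{equation}
For the second, the integral over $[r/2,r]$ is at most $Cr^{1/2-\alpha}I(r)^{1/2}\le Cr^\beta\Psi^*$, and we sum over dyadic intervals.

\emph{Step 2. Bounds at $(t,x)$.} Let $0<\delta\le\delta_0$ and $m=m(t,x)$. By \eqref{adj},
\[
p_t=\E\Big[e^{\delta A}p_{t+\delta}+\int_0^\delta e^{lA}R_{t+l}\,dl\Big].
\]
Lemma \ref{basic} and \eqref{Ir} therefore give $|p_t|_\alpha\le Cm^c\delta^{-\alpha}+C\delta^\beta\Psi^*$.

Next average \eqref{second} over $s\in[t+\delta/2,t+\delta]$, and use Lemma \ref{tangent} with $\vartheta=\theta$. By Lemma \ref{basic}, the first term on the right is at least $-C(m/\delta)^c|h|^2_{-\theta}$. Since $\frac14+2\theta\le\alpha$, the second is at least $-C\delta^\beta\Psi^*|h|^2_{-\theta}$, by \eqref{Ir}. We conclude that, for a fixed exponent $c_1$,
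\begin{equation}\label{vs}
1+|v_t|+|\nabla v|_\alpha\le\varsigma,\quad\nabla^2v\ge-\varsigma S^{-2\theta}\quad\text{at }(t,x),\qquad\varsigma:=C(m/\delta)^{c_1}+C\delta^\beta\Psi^* .
\end{equation}
In particular $M_t+\varsigma\Gamma P_n\ge0$. Let $a:=\sigma^n(\sigma^n)^*(x,u_1)$. From \eqref{soft}, \eqref{hjbn} and $\alpha+\kappa>1$ we get $\Tr(aM_t)\le Cm\varsigma$. Hence
\[
\nu\|M_t+\varsigma\Gamma P_n\|_1\le\Tr\big(a(M_t+\varsigma\Gamma P_n)\big)\le Cm\varsigma,
\]
and so $\Psi(t,x)\le Cm\varsigma$.

\emph{Step 3. Absorption.} Let $k:=1+c_1+c_1/\beta$ and $\mathcal N:=\sup\Psi/m^k$, the supremum being over $[0,T)\times H_n$. It is finite for fixed $n$. Lemma \ref{statelem} gives $\Psi^*\le C\mathcal Nm^k$. Choose $\delta=\varepsilon m^{-1/\beta}$ with $\varepsilon\le\frac12$, so that $\delta\le\delta_0$. Then
\[
\Psi(t,x)\le C\big(\varepsilon^{-c_1}+\varepsilon^\beta\mathcal N\big)m^k .
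\]
For small $\varepsilon$ this yields $\mathcal N\le C$. Together with \eqref{Ir} and \eqref{vs}, this proves the theorem.
\end{proof}

\section{Classical solutions to HJB equations: existence}

Extend $v^n$ by $v^n(t,x):=v^n(t,P_nx)$. The pointwise bounds of Lemma \ref{basic} then hold on $[0,T)\times H$, and \eqref{bounds} holds on $\cD$.

\begin{theorem}\label{exist}
Along a subsequence, $v^n$ converges pointwise on $[0,T)\times H$ to a classical solution $v$ of \eqref{hjb}, and
\begin{equation}\label{cc}
\bD v^n(z_n)\to\bD v(z)\ \text{ in }\R\times H^{1-\kappa}\times\cS_1\qquad\text{whenever }z_n\to z\text{ in }\cD .
\end{equation}
\end{theorem}

We shall use twice the following elementary fact about maps between metric spaces. If $f_n(z_n)\to f(z)$ whenever $z_n\to z$, then $f$ is continuous and the convergence is uniform on compact sets.

\begin{proof}
\emph{Step 1. The limit and its gradient.} By Lemma \ref{basic}, the $v^n$ are uniformly bounded and uniformly Lipschitz on bounded subsets of $[0,T']\times H$, for $T'<T$. We pass to a subsequence converging pointwise to a continuous $v$ of linear growth.

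Given $x_0\in H$ and $\varepsilon>0$, the continuity of $\phi$, linear growth and \eqref{close} give
\[
|\phi^n(y)-\phi(x_0)|\le\varepsilon+C_{\varepsilon,x_0}|y-x_0|,\qquad y\in H_n,
\]
for large $n$. Taking expectations in \eqref{rep} and using \eqref{incr}, we see that $v(t,x)\to\phi(x_0)$ as $(t,x)\to(T,x_0)$.

Let $z_n\to z$ in $\cD$. By \eqref{bounds}, $\nabla v^n(z_n)$ is relatively compact in $H^{1-\kappa}$, and $\partial_k^2v^n$ is bounded near $z$ uniformly in $n$. So any limit point $p$ satisfies $|v(z+(0,le_k))-v(z)-l\la p,e_k\ra|\le C_kl^2$ for small $l$. Thus $\nabla v(z)$ exists and
\begin{equation}\label{gradconv}
\nabla v^n(z_n)\to\nabla v(z)\quad\text{in }H^{1-\kappa}.
\end{equation}

\emph{Step 2. The limit set.} Fix $z_0=(t_0,x_0)\in\cD$. Put
\[
p^0:=\nabla v(z_0),\qquad F(M):=\la Ax_0,p^0\ra+\bH(x_0,p^0,M).
\]
Let $\mathcal V$ be the set of $(t,x)\in\cD$ with $t\le(t_0+T)/2$ and $|x-x_0|_\kappa\le1$. Fix a constant $\varsigma$ such that $\nabla^2v^n\ge-\varsigma S^{-2\theta}$ on $\mathcal V$ for all $n$. We write $\wM:=M+\varsigma\Gamma$.

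Give pairs $(w,M)$, consisting of a number and an infinite matrix, the topology of entrywise convergence. Let $\cK$ be the set of all limits
\begin{equation}\label{seq}
(w,M)=\lim_i(w_i,M_i),\qquad(w_i,M_i):=(v^{n_i}_t,\nabla_G^2v^{n_i})(z_i),
\end{equation}
where $n_i\to\infty$ and $z_i=(t_i,x_i)\to z_0$ in $\cD$. We may always take $x_i\in H_{n_i}$. The set $\cK$ is nonempty and compact. For each of its elements, $\wM\ge0$, and $M\in\cS_1$ by Fatou's lemma.

Suppose that in \eqref{seq} we also have $\Tr M_i\to\Tr M+d$. Then $d\ge0$, again by Fatou's lemma. We claim that
\begin{gather}
w+F(M)+\tfrac\nu2d\le0,\label{defect}\\
d=0\quad\Longrightarrow\quad\|M_i-M\|_1\to0\ \text{ and }\ w+F(M)=0.\label{nodefect}
\end{gather}
Fix $j$. By \eqref{close}, $a_i:=\sigma^{n_i}(\sigma^{n_i})^*(x_i,u_j)$ converges strongly to $a:=\sigma\sigma^*(x_0,u_j)$. Hence $c_i:=(a_i-\nu P_{n_i})^{1/2}$ converges strongly to $(a-\nu I)^{1/2}$. The operators $\wM_i$ are eventually nonnegative and converge weakly to $\wM$. Fatou's lemma gives
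\[
\liminf_i\Tr(a_i\wM_i)=\liminf_i\Big(\nu\Tr(P_{n_i}\wM_i)+\sum_k\la\wM_ic_ie_k,c_ie_k\ra\Big)\ge\Tr(a\wM)+\nu d .
\]
Also $\Tr(a_i\Gamma)\to\Tr(a\Gamma)$. From \eqref{soft}, \eqref{hjbn} and \eqref{gradconv} we obtain
\[
w+\la Ax_0,p^0\ra+\cH(x_0,p^0,M,u_j)+\tfrac\nu2d\le0 .
\]
Taking the supremum over $j$ proves \eqref{defect}. If $d=0$, then \eqref{trace}, applied to $\wM_i$, gives $\|M_i-M\|_1\to0$. We can then pass to the limit in \eqref{hjbn}, using \eqref{close}, \eqref{soft} and Lemma \ref{ham}. This proves \eqref{nodefect}.

\emph{Step 3. The limit set is a point.} Let $\mathcal L$ consist of the functions $w$ and $\la Mh,h\ra$ on $\cK$, where $h$ is a finite rational combination of the $e_k$. By Lemmas \ref{conc} and \ref{unique} below, $\cK$ has only one extremal point $(w^*,M^*)$, and $w^*+F(M^*)=0$.

By Lemma \ref{lex}, every $(w,M)\in\cK$ satisfies $w\ge w^*$ and $M\ge M^*$. For any sequence as in Step 2, Lemma \ref{ham} and \eqref{defect} give
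\[
(w-w^*)+\nu\Tr(M-M^*)+\tfrac\nu2d\le0 .
\]
All three terms are nonnegative. Hence $(w,M)=(w^*,M^*)$ and $d=0$, and $M_i\to M^*$ in trace norm.

Every sequence $z_n\to z_0$ has a subsequence of the kind considered in Step 2. Therefore $\bD v^n(z_n)\to(w^*,p^0,M^*)$ whenever $z_n\to z_0$. This limit is a continuous function of $z_0$, and the convergence is uniform on segments. It is therefore equal to $\bD v$. The growth bound follows from \eqref{bounds}, and the equation at $z_0$ is $w^*+F(M^*)=0$.
\end{proof}

We now prove the statements about extremal points used in Step 3. We keep the notation of Step 2.

Let $(w^*,M^*)$ be extremal, and let $(n_i,z_i)$ be a sequence for it as in \eqref{seq}. Consider the optimal trajectory $X$ of $v^{n_i}$ from $z_i$. For small $r>0$, put
\[
\tau:=t_0+r,\qquad\bar x:=e^{rA}x_0,\qquad\lambda:=r^{-9/10}.
\]
For fixed $r$, each of the quantities
\begin{equation}\label{small}
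\begin{gathered}
|t_i-t_0|,\qquad\big|G^{-1}(e^{(\tau-t_i)A}x_i-\bar x)\big|,\qquad\big|\Tr\Pi_\lambda(M_i-M^*)\big|,\\
|\nabla v^{n_i}(z_i)-p^0|,\qquad\big\|\nabla v^{n_i}(\tau,X_\tau)-\nabla v(\tau,X_\tau)\big\|_{L^2}
\end{gathered}
\end{equation}
tends to zero as $i\to\infty$. For the last one, we use the tightness of $X_\tau$ in $H^\kappa$, the convergence \eqref{gradconv} and the polynomial bounds.

Take $r=r_i:=2^{-i}$, and thin out the sequence $(n_i,z_i)$ so that all quantities in \eqref{small} are at most $r^2$. We drop the index $i$, writing $(t,x)$ for $z_i$. All limits below are taken as $i\to\infty$. Let
\[
\Av f_s:=\frac1{\tau-t}\,\E\int_t^\tau f_s\,ds .
\]
Under this averaging, $(s,X_s)\to z_0$ in probability in $\cD$, by Lemma \ref{statelem}. By \eqref{bounds}, the variables $w_s$, $|p_s|_\alpha$ and $\|M_s\|_1$ have moments of all orders, bounded uniformly in $i$ and $s\in[t,\tau]$.

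\begin{lemma}\label{conc}
We have $\Av\big(|w_s-w^*|^2+\|M_s-M^*\|_1^2\big)\to0$ and $w^*+F(M^*)=0$.
\end{lemma}

\begin{proof}
Apply \eqref{second} with initial vector $Gh$. Lemma \ref{tangent} with $\vartheta=0$ and \eqref{rho} give, for $t\le s\le\tau$,
\begin{equation}\label{super}
\begin{gathered}
\la M_th,h\ra\ge\E\big\la M_s(e^{(s-t)A}h+\tilde\eta_s),\,e^{(s-t)A}h+\tilde\eta_s\big\ra-Cr^{\alpha-1/4}|Gh|^2,\\
\|\tilde\eta_s\|_{L^4}^2\le Cr^{1-2\theta}|Gh|^2 .
\end{gathered}
\end{equation}

\emph{Step 1. Entrywise convergence.} For fixed $h\in\bigcup_kH_k$, it follows that $\limsup\Av\la M_sh,h\ra\le\la M^*h,h\ra$. Also $\Av w_s=w_t\to w^*$. The laws of $(w_s,M_s)$ under $\Av$ are tight for entrywise convergence. Any neighborhood of $\cK$ contains $(v^n_t,\nabla_G^2v^n)(z)$ when $n$ is large and $z$ is close to $z_0$. So every limit law $\mu$ is carried by $\cK$. By uniform integrability, $\int\ell\,d\mu\le\ell(w^*,M^*)$ for all $\ell\in\mathcal L$. Extremality now gives
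\begin{equation}\label{entry}
(w_s,M_s)\to(w^*,M^*)\quad\text{entrywise, in probability under }\Av .
\end{equation}

\emph{Step 2. Low frequencies.} Sum \eqref{super} over $h=e_k$ with $k\le n$ and $\lambda_k\le\lambda$. Denote the corresponding remainders by $\tilde\eta^k$, and put $E_s:=\sum_k|\tilde\eta^k_s|^2$. We have
\[
\sum_k|Ge_k|^2\le\lambda^{2\theta}\Tr\Gamma=Cr^{-0.468}.
\]
Since $\alpha-\frac14=0.57$ and $1-2\theta=0.48$, both $r^{\alpha-1/4}\sum_k|Ge_k|^2$ and $\sup_s\|E_s\|_{L^2}$ tend to zero. The sum of the quadratic forms on the right of \eqref{super} differs from $\Tr\Pi_\lambda M_s$ by at most
\[
Cr\lambda\|M_s\|_1+2\|M_s\|_2E_s^{1/2}+\|M_s\|E_s,
\]
and the expectation of this tends to zero. By \eqref{small},
\[
\limsup\Av\Tr\Pi_\lambda M_s\le\lim\Tr\Pi_\lambda M_t=\Tr M^* .
\]

\emph{Step 3. High frequencies.} By \eqref{energy}, \eqref{trZ} and \eqref{rho},
\[
\Av\|Q_\lambda M_s\|_1^2\le C\big(r^{-1}\lambda^{2\theta-2\alpha}+\lambda^{2\theta-1}r^{-\theta/\alpha}\big)\le C\big(r^{0.008}+r^{0.1}\big)\to0 .
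\]
Together with Step 2, this gives $\limsup\Av\Tr M_s\le\Tr M^*$.

\emph{Step 4. Conclusion.} By this inequality and \eqref{entry}, for each fixed $k$,
\[
\limsup\Av\Tr(I-P_k)\wM_s\le\Tr(I-P_k)\wM^* .
\]
We have $\wM_s\ge0$ on the event $(s,X_s)\in\mathcal V$. Its complement makes a vanishing contribution, by the moment bounds. Apply \eqref{trace} and \eqref{entry}, and let $k\to\infty$. We get $\Av\|M_s-M^*\|_1\to0$. The moment bounds give the first assertion.

In particular, there are deterministic points converging to $z_0$ along which $(v^n_t,\nabla_G^2v^n)$ converges to $(w^*,M^*)$ in $\R\times\cS_1$. The second assertion follows from \eqref{nodefect}.
\end{proof}

We next rescale the increments of the state and of the gradient. Put
\[
\sx:=r^{-1/2}G^{-1}(X_\tau-\bar x),\qquad\sfp:=r^{-1/2}G\big(\nabla v(\tau,X_\tau)-p^0\big)+\varsigma\Gamma\sx,\qquad N:=r^{-1/2}\int_t^\tau\bar\sigma_s\,dW_s .
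\]
The vector $\sx$ behaves like white noise, and its norm is not bounded in probability. For this reason, part (iii) of the next lemma does not follow from part (ii).

\begin{lemma}\label{blow}
The following hold.
\begin{description}
\item[(i)] $\E\la\sx,h\ra^2\le C|h|^2$ for all $h\in H$, and $\E|\Lambda(\sx-N)|^2\to0$ for every Hilbert-Schmidt operator $\Lambda$.
\item[(ii)] $\E|\sfp-\wM^*\sx|^2\to0$.
\item[(iii)] $\E\la\sfp,\sx\ra-\E\la\wM^*N,N\ra\to0$.
\end{description}
\end{lemma}

\begin{proof}
Let $O:=r^{-1/2}\int_t^\tau e^{(\tau-s)A}\bar\sigma_s\,dW_s$. By \eqref{small} and the bound on the drift, $\|\sx-O\|_{L^2}\le Cr^{1/2}$. Part (i) follows from It\^o's isometry, since $\sup_{l\le2r}\|\Lambda(e^{lA}-I)\|_2\to0$.

Let $\Pi:=\Pi_{1/r}$, and write
\[
\nabla v(\tau,X_\tau)-p^0=\int_t^\tau\Pi Z_s\bar\sigma_s\,dW_s+\Delta .
\]
By \eqref{adj} and \eqref{small}, $\Delta$ equals $(I-\Pi)(p_\tau-p_t)+\int_t^\tau\Pi(Sp_s-R_s)\,ds$, up to an error of $L^2$ norm at most $2r^2$. The bound on $|p_s|_\alpha$, inequality \eqref{rho} and $\beta>0$ give
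\[
\|\Delta\|_{L^2}\le C\big(r^\alpha+r\cdot r^{\alpha-1}+r^{1-\theta/(2\alpha)}\big)\le Cr^\alpha .
\]
We thus have
\[
\sfp=Y+\varsigma\Gamma\sx+r^{-1/2}G\Delta,\qquad Y:=r^{-1/2}\int_t^\tau\Pi M_s\bar\sigma_s\,dW_s .
\]
By Lemma \ref{conc}, $\E|Y-M^*N|^2\le C\Av\|\Pi M_s-M^*\|_2^2\to0$. With (i), this proves (ii).

For (iii), Lemma \ref{statelem} and \eqref{small} give $\|X_\tau-\bar x\|_{L^2}\le Cr^{1/2-\theta}$. Hence
\[
\big|\E\la r^{-1/2}G\Delta,\sx\ra\big|=r^{-1}\big|\E\la\Delta,X_\tau-\bar x\ra\big|\le Cr^{\alpha-1/2-\theta}\to0 .
\]
Next, $\E\la\Gamma\sx,\sx\ra-\E\la\Gamma N,N\ra\to0$ by (i), and $\E\la Y,\sx-O\ra\to0$. Finally, It\^o's isometry and Lemma \ref{conc} give
\[
\E\la Y,O\ra-\E\la M^*N,N\ra=\frac{\tau-t}r\,\Av\Tr\Big(\big(e^{(\tau-s)A}\Pi M_s-M^*\big)\bar\sigma_s\bar\sigma_s^*\Big)\to0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{unique}
The set $\cK$ has only one extremal point.
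\end{lemma}

\begin{proof}
Let $(w^1,M^1)$ and $(w^2,M^2)$ be extremal. Carry out the preceding construction for each of them. The numbers $r$ and $\tau$ and the point $\bar x$ are the same in both cases. We call the resulting random variables of type $1$ and type $2$.

\emph{Step 1. Monotonicity.} Let $\mathcal E(y):=C|y-x_0|_\kappa^c\,\mathbf 1_{\{|y-x_0|_\kappa>1\}}$, with $C$ and $c$ large. For $y,y'\in H^\kappa$,
\begin{equation}\label{mono}
\la\nabla v(\tau,y)-\nabla v(\tau,y'),y-y'\ra+\varsigma|y-y'|^2_{-\theta}\ge-\mathcal E(y)-\mathcal E(y').
\end{equation}
If both $(\tau,y)$ and $(\tau,y')$ lie in $\mathcal V$, this follows from the choice of $\varsigma$ and \eqref{gradconv}. Otherwise it follows from the polynomial growth of $\nabla v$. Since $e^{(\tau-t)A}x\to x_0$ in $H^\kappa$, inequality \eqref{incr} with $\rho=\kappa$ and large $k$ gives $\E\,\mathcal E(X_\tau)=o(r)$.

Put $\xi:=\la\sfp,\sx\ra+r^{-1}\mathcal E(X_\tau)$. Take variables of type $j$, and independent variables of type $k$, marked by primes. Then \eqref{mono} reads
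\begin{equation}\label{pair}
\xi+\xi'\ge\la\sfp,\sx'\ra+\la\sfp',\sx\ra .
\end{equation}
With $j=k$, integrating out the primed variables gives
\[
\xi\ge-\E\xi+\la\sfp,\E\sx\ra+\la\E\sfp,\sx\ra .
\]
By Lemma \ref{blow}, $\E\xi$ is bounded and the right side is bounded in $L^2$. So the negative part of $\xi$ is uniformly integrable, and $\xi$ is bounded in $L^1$.

\emph{Step 2. Limit laws.} Define the Hilbert-Schmidt operator $\Lambda:H\to H\times H$ and the vector $\zeta$ by
\[
\Lambda h:=\big((\wM^1)^{1/2}h,\,(\wM^2)^{1/2}h\big),\qquad\zeta=(\zeta_1,\zeta_2):=\Lambda N .
\]
The vector $\zeta$ is bounded in $L^4$. It is tight, since it is centered with covariance at most $C\Lambda\Lambda^*$. Along a subsequence, the law of $(\zeta,\xi)$ of type $j$ converges to a law $\mu_j$, for $j=1,2$. Lemma \ref{blow}(iii) and Fatou's lemma give
\begin{equation}\label{fatou}
\int\xi\,d\mu_j\le\int|\zeta_j|^2\,d\mu_j<\infty .
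\end{equation}
By independence and Lemma \ref{blow},
\[
\E\la\sfp-\wM^j\sx,\sx'\ra^2\le C\,\E|\sfp-\wM^j\sx|^2\to0 .
\]
It follows that $\la\sfp,\sx'\ra-\la\zeta_j,\zeta'_j\ra\to0$ in probability, and similarly for $\la\sfp',\sx\ra$. Passing to the limit in \eqref{pair}, we obtain
\begin{equation}\label{limpair}
\xi+\xi'\ge\la\zeta_j,\zeta'_j\ra+\la\zeta_k,\zeta'_k\ra
\end{equation}
almost everywhere for $\mu_j\otimes\mu_k$. By continuity, it holds everywhere on $\supp\mu_j\times\supp\mu_k$.

Taking $j=k$ and the same point twice gives $\xi\ge|\zeta_j|^2$ on $\supp\mu_j$. By \eqref{fatou}, equality holds there. So \eqref{limpair} with $j=1$ and $k=2$ becomes
\begin{equation}\label{supports}
|\zeta_1|^2+|\zeta'_2|^2\ge\la\zeta_1,\zeta'_1\ra+\la\zeta_2,\zeta'_2\ra\qquad\text{on }\supp\mu_1\times\supp\mu_2 .
\end{equation}

\emph{Step 3. The supports are large.} Let $h\in\bigcup_kH_k$. By Girsanov's theorem, there is a probability $\mathbb Q$ under which $W$ has drift
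\[
r^{1/2}(\tau-t)^{-1}\bar\sigma_s^*(\bar\sigma_s\bar\sigma_s^*)^{-1}h\quad\text{on }[t,\tau],
\]
and $\E(d\mathbb Q/d\mathbb P)^2\le e^{C|h|^2}$. Under $\mathbb Q$, the vector $N-h$ is a stochastic integral, and $\E_{\mathbb Q}|\zeta-\Lambda h|^2\le C\|\Lambda\|_2^2$. Thus there is $C_0$, independent of $h$, such that $\mathbb Q(|\zeta-\Lambda h|\le C_0)\ge\frac12$. By the Cauchy-Schwarz inequality,
\[
\mathbb P\big(|\zeta-\Lambda h|\le C_0\big)\ge\tfrac14e^{-C|h|^2}.
\]
This closed set has positive measure under $\mu_1$ and $\mu_2$, so it meets both supports.

\emph{Step 4. Conclusion.} Let $h,h'\in\bigcup_kH_k$ and $l>0$. Apply \eqref{supports} at points with $|\zeta-l\Lambda h|\le C_0$ and $|\zeta'-l\Lambda h'|\le C_0$. Dividing by $l^2$ and letting $l\to\infty$, we find
\[
\la\wM^1h-\wM^2h',\,h-h'\ra\ge0 .
\]
Take $h'=h\pm\varepsilon e_k$, divide by $\varepsilon$, and let $\varepsilon\downarrow0$. This gives $\la(M^1-M^2)h,e_k\ra=0$. Hence $M^1=M^2$, and $w^1=w^2$ by Lemma \ref{conc}.
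\end{proof}

\section{Classical solutions to HJB equations: uniqueness and optimal feedback}

\begin{proof}[Proof of Theorem \ref{main}]
A classical solution exists by Theorem \ref{exist}. Let $v$ be any classical solution, and define $\mathfrak g$ with $v$ in place of $V$.

\emph{Step 1. It\^o's formula.} Fix $(t,x)$, a control $\bu$, and $t<t'<T'<T$. Apply the finite-dimensional It\^o formula to $v(s,P_kX_s)$ on $[t',T']$ and take expectations. As $k\to\infty$, we have $P_kX_s\to X_s$ in $H^\kappa$, with $|P_kX_s|_\kappa\le|X_s|_\kappa$. Definition \ref{classical}, Lemma \ref{statelem} and dominated convergence give
\begin{equation}\label{ito}
\E v(t',X_{t'})-\E v(T',X_{T'})=\E\int_{t'}^{T'}\big[q(X_s,u_s)+\mathfrak g(s,X_s,u_s)\big]ds .
\end{equation}
As $\bu$ varies, the laws of $X$ are tight in $C([t,T];H)$ and have bounded moments. Hence
\[
\E v(t',X_{t'})\to v(t,x)\ \text{ as }t'\downarrow t,\qquad\E v(T',X_{T'})-\E\phi(X_T)\to0\ \text{ as }T'\uparrow T,
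\]
uniformly in $\bu$. By monotone convergence, \eqref{gap} holds with $v$ in place of $V$. In particular $v\ge V$.

\emph{Step 2. Nearly optimal controls.} Let $\varepsilon>0$. By the uniformity just noted, we can fix $t'$ and $T'$ such that
\[
v(t,x)-J(t,x,\bu)\le\varepsilon+\E\int_{t'}^{T'}\mathfrak g(s,X_s,u_s)\,ds\qquad\text{for all }\bu .
\]
Let $\mathbf a_\varepsilon(s,y)$ be the first element $u_j$ of the dense sequence with $\mathfrak g(s,y,u_j)<\varepsilon$. This map is Borel. Given a partition $\{s_k\}$ of $[t',T']$, use the control $\mathbf a_\varepsilon(s_k,X_{s_k})$ on $[s_k,s_{k+1})$, and a constant control elsewhere.

By Lemma \ref{ham}, the functions $\mathfrak g(\cdot,\cdot,u)$ are uniformly equicontinuous on compact subsets of $\cD$. The laws of $X$ are tight in $C([t',T'];H^\kappa)$, and $\mathfrak g(s,X_s,u_s)$ has bounded moments on $[t',T']$. So the expected integral above is at most $2\varepsilon T$ if the partition is fine enough. Therefore $v=V$. This proves (i) and (ii), and shows that $V$ does not depend on the probability space.

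\emph{Step 3. The closed-loop equation.} Let $(t,x)\in\cD$. Use the control $\mathbf a(s_k,X_{s_k})$ on partitions of $[t,T]$ with mesh tending to zero. The corresponding states are tight in $C([t,T];H^\kappa)$. By the continuity of $\mathbf a$, $b$ and $\sigma^*e_j$, under any limit law the processes
\[
\la X_s-x,e_j\ra-\int_t^s\big(\la X_l,Ae_j\ra+\la b,Ge_j\ra\big)dl
\]
are martingales with brackets $\int_t^s\la\sigma^*Ge_j,\sigma^*Ge_k\ra\,dl$. Here $b$ and $\sigma$ are evaluated at $(X_l,\mathbf a(l,X_l))$. The martingale representation theorem \cite[Chapter 8]{DPZ}, applied in $H^{-\theta}$, provides a cylindrical Wiener process on an extension of the probability space for which $X$ solves the closed-loop equation. The control is optimal by (ii).
\end{proof}

\begin{remark}
By uniqueness, the whole sequence $v^n$ converges to $V$ in the sense of \eqref{cc}. Thus the finite-dimensional equations approximate every derivative that enters the feedback law.
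\end{remark}

\begin{example}[The heat equation with controlled white noise]
Consider \eqref{she} with Dirichlet boundary conditions. Here $H=\Xi=L^2(0,1)$, $\gamma=0$ and $\lambda_k=\pi^2k^2$, so $\Tr\Gamma<\infty$. Let $U_0\subset\R^d$ be compact, and let $U$ be the set of measurable maps $(0,1)\to U_0$, with the $L^2$ metric. Let $b_0,\sigma_0,q_0:\R\times U_0\to\R$ be continuous, with bounded first and second derivatives in the first variable. Suppose that $\sigma_0$ lies between two positive constants. Put $q(x,u):=\int_0^1q_0(x(\xi),u(\xi))\,d\xi$, and let $\phi$ be continuous with linear growth.

Assumption \ref{ass}(ii) follows from dominated convergence. If $\mathsf m_f$ denotes multiplication by $f$, then
\[
\|S^{-\theta}\mathsf m_f\|_2^2=\sum_k\lambda_k^{-2\theta}|fe_k|^2\le2|f|^2\Tr\Gamma .
\]
Together with the Sobolev embedding $H^{1/8}=D(S^{1/8})\subset L^4(0,1)$, this gives Assumption \ref{ass}(iii).

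For $M=\sum_k\mu_k\,\psi_k\otimes\psi_k\in\cS_1$ with orthonormal $\psi_k$, put $\diag M:=\sum_k\mu_k\psi_k^2$. Since $\Tr(\mathsf m_fM)=\int_0^1f\diag M$ for bounded $f$, the map $\diag$ is a linear contraction from $\cS_1$ to $L^1(0,1)$. Thus $\diag\nabla^2V$ is continuous from $\cD$ to $L^1(0,1)$, and at every point of $\cD$,
\[
V_t+\la x'',\nabla V\ra+\int_0^1\max_{a\in U_0}\Big\{\tfrac12\sigma_0^2(x(\xi),a)\,(\diag\nabla^2V)(\xi)+b_0(x(\xi),a)\,\nabla V(\xi)+q_0(x(\xi),a)\Big\}d\xi=0 .
\]

For instance, let $U_0=I_1\times I_2$ be a product of compact intervals with $I_2\subset(0,\infty)$, and let
\[
b_0=b_1(y)+a_1,\qquad\sigma_0=\sqrt{a_2}\,\sigma_1(y),\qquad q_0=q_1(y)-\tfrac12|a|^2 .
\]
The unique maximizer is
\[
a_1(\xi)=\operatorname{proj}_{I_1}\big(\nabla V(t,x)(\xi)\big),\qquad a_2(\xi)=\operatorname{proj}_{I_2}\Big(\tfrac12\sigma_1^2(x(\xi))\,\big(\diag\nabla^2V(t,x)\big)(\xi)\Big).
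\]
It is continuous from $\cD$ to $U$. By Theorem \ref{main}, an optimal control exists in the weak formulation for every $(t,x)\in\cD$, and every optimal control is given by this feedback law.
\end{example}

\begin{example}[Higher space dimension]
Let $A$ be the Dirichlet Laplacian on a bounded smooth domain in $\R^d$. By Weyl's law, Assumption \ref{ass}(i) holds for every $\gamma\ge(d-1)/4$. One may take, for instance, $\sigma(x,u)$ to be multiplication by a control $u(\xi)\in[1,2]$. For $\gamma>d/4$, the diffusion $G\sigma$ is Hilbert-Schmidt, and \eqref{state} is a state equation of the kind studied in \cite{TZ}.
\end{example}

\section{Classical solutions to HJB equations: failure of H\"older estimates}

The continuity of the Hessian in Theorem \ref{main} cannot be improved on the H\"older scale. We show this using self-similar solutions of Barenblatt's equation; anomalous exponents for that equation were studied in \cite{KPV}. In this section, constants may depend on $n$, except for $c_0$.

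\begin{theorem}\label{sharp}
\begin{description}
\item[(i)] There is $c_0>0$ such that, for all large $n$, the equation
\begin{equation}\label{bar}
\omega_s+\tfrac12\max\{\Delta\omega,4\Delta\omega\}=0\quad\text{in }(0,\infty)\times\R^n
\end{equation}
has a $C^{1,2}$ solution with $\omega(s,0)=s^{1+\mu_n}$ and $|\omega(s,y)|\le C(s+|y|^2)^{1+\mu_n}$, where $0<2\mu_n\le e^{-c_0n}$. Hence the exponent in the interior Evans-Krylov estimate for \eqref{bar} is at most $e^{-c_0n}$.
\item[(ii)] There are data satisfying Assumption \ref{ass}, with $\gamma=0$, $b=q=0$, $\sigma$ independent of $x$, and $\phi$ bounded and Lipschitz, for which $t\mapsto\nabla^2V(t,0)$ is not H\"older continuous in operator norm, with any exponent, on any interval $[0,\varepsilon]$.
\end{description}
\end{theorem}

\begin{proof}
(i) The operator $L_a:=-\frac a2\Delta+\frac12y\cdot\nabla$ is symmetric for the Gaussian law $N(0,aI)$ and has compact resolvent. Let $\mu_-(R)$ be the first Dirichlet eigenvalue of $L_1$ in $\{|y|<R\}$, and $\mu_+(R)$ that of $L_4$ in $\{|y|>R\}$. Both are positive and continuous. The first decreases and tends to infinity as $R\to0$. The second increases and tends to infinity as $R\to\infty$. So they have a common value $\mu=\mu_n$ at some $R$.

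By monotonicity, $\mu\le\max\{\mu_-(R_0),\mu_+(R_0)\}$, where $R_0=\frac32\sqrt n$. Use $\min\{1,\big||y|-R_0\big|\}$ in the two Rayleigh quotients. Under $N(0,aI)$, the norm $|y|$ concentrates around $\sqrt{an}$ with Gaussian tails. This gives $2\mu\le e^{-c_0n}$ for large $n$.

The two positive eigenfunctions at radius $R$ are radial and have nonzero boundary derivatives. Join a negative multiple of the inner one to a positive multiple of the outer one to form $\psi\in C^1(\R^n)$, with $\psi(0)=-(1+\mu)$. Outside the ball, $\psi$ is a multiple of Tricomi's confluent hypergeometric function $U(-\mu,n/2,|y|^2/8)$. Hence $\psi(y)=O(|y|^{2\mu})$ at infinity.

Put $f(s,y):=s^\mu\psi(y/\sqrt s)$. Let $g:=2f$ where $f\le0$, and $g:=f/2$ where $f>0$. Then $g_s+\Delta f=0$ on both sides of the surface $|y|=R\sqrt s$. This also holds in distributions, since $g$ is continuous and $f$ is $C^1$. Define
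\[
\omega(s,y):=s^{1+\mu}+\int_0^{|y|}\rho^{1-n}\int_0^\rho l^{n-1}g(s,l)\,dl\,d\rho,
\]
so that $\Delta\omega=g$. The function $\omega_s+f$ is harmonic and radial in $y$, and it vanishes at $y=0$. Therefore
\[
\omega_s=-f=-\tfrac12\max\{g,4g\},
\]
which is \eqref{bar}. The formula for $\omega$ gives the stated growth, and also $|\nabla\omega|\le C(s+|y|^2)^{1/2+\mu}$.

(ii) Let $T=1$ and $H=\Xi=\bigoplus_{n\ge n_0}\R^n$, with $n_0$ large. Let $U=\prod_{n\ge n_0}[1,2]$. On the summand $\R^n$, let $A=-2^n$ and $\sigma(u)=u_n$. Take $\phi(x)=\sum_n2^{-n}\phi_n(x^n)$, where each $\phi_n$ is bounded by $1$ and is $1$-Lipschitz. Assumption \ref{ass} holds. The summands are controlled separately, so
\[
V(t,x)=\sum_n2^{-n}V_n(t,x^n),
\]
where $V_n$ is the classical solution of the HJB equation on $\R^n$ with terminal reward $\phi_n$. It remains to choose $\phi_n$.

Fix $n$, and put $s(t):=\int_0^te^{-2^{n+1}(1-l)}dl$. The function $\omega(s(t),e^{-2^n(1-t)}x)$ solves the HJB equation on $\R^n$ for $t>0$. By finite-dimensional verification, it is the value function for the terminal reward $\bar\phi:=\omega(s(1),\cdot)$. At $x=0$ it equals $s(t)^{1+\mu}$. Its second difference there, at the times $h,2h,3h$, is at least $ch^{1+\mu}$ for small $h$.

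Compose $\bar\phi$ with the projection onto the ball of radius $\rho:=h^{-\mu/6}$. The state has moments of all orders, uniformly in the control. So this changes the value at $x=0$ by $O(\rho^{-k})$ for every $k$, and in particular by $o(h^2)$. The supremum norm and the Lipschitz constant of the new reward are at most $C\rho^3$. Let $\phi_n$ be the new reward divided by $C\rho^3$.

The second difference of $V_n(\cdot,0)$ is then at least $ch^{1+3\mu/2}$. So $\partial_tV_n(\cdot,0)$ oscillates by at least $ch^{3\mu/2}$ on $[h,3h]$. By the equation at $x=0$, the same is true of $\nabla^2V_n(\cdot,0)$, with a smaller $c$. Choose $h=h_n<1/n$ so small that $2^{-n}ch^{3\mu/2}\ge h^{2\mu}$.

With these choices, $\nabla^2V(\cdot,0)$ oscillates by at least $h_n^{2\mu_n}$ on $[h_n,3h_n]$. Since $h_n\to0$ and $\mu_n\to0$, the assertion follows.
\end{proof}

\end{document}
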